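# The Whittaker Plancherel theorem for every nilpotent orbit, with exact multiplicities

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Whittaker Plancherel theorem decomposes the representation of a real reductive group induced from a generic character of a maximal unipotent subgroup. We extend it to the generalized Whittaker model of every real nilpotent orbit, with pointwise inversion for all smooth vectors. The multiplicity of a tempered representation is the symplectic volume of the intersection of its coadjoint orbit with the Slodowy slice. The method also proves the archimedean Mœglin–Waldspurger conjecture for all irreducible unitary representations of real reductive algebraic groups.

## 1. Introduction

### 1.1 Setting

Let $G$ be a real reductive group in the sense of [W1]. Identify $\mathfrak g$ with $\mathfrak g^*$ by a nondegenerate invariant symmetric form $\langle\,,\rangle$. Let $\mathcal O\subset\mathfrak g$ be any nilpotent orbit, of dimension $2d$. Choose an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $f\in\mathcal O$. Let $\mathfrak g_j$ be the $j$-eigenspace of $\operatorname{ad}h$, so that $f\in\mathfrak g_{-2}$.

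The form $\omega(X,Y)=\langle f,[X,Y]\rangle$ is symplectic on $\mathfrak g_1$. Choose a Lagrangian $\mathfrak l\subset\mathfrak g_1$ and put
$$\mathfrak n=\mathfrak l\oplus\mathfrak g_{\ge2},\qquad N=\exp\mathfrak n,\qquad \chi(\exp Z)=e^{i\langle f,Z\rangle},\qquad S=f+\mathfrak g^e .$$
Then $\dim\mathfrak n=d$, $\chi$ is a character of $N$, and $S$ is the Slodowy slice. Every generic character of a maximal unipotent subgroup arises in this way [W1, Appendix B]. Fix Haar measures on $G$ and $N$.

For an irreducible unitary representation $(\pi,H_\pi)$, let $V_\pi$ be its space of smooth vectors. Inner products $(\,,)$ are linear in the first variable. Let $\mathrm{Wh}(\pi)$ be the space of continuous functionals $\ell$ on $V_\pi$ with $\ell\circ\pi(n)=\chi(n)\ell$ for $n\in N$. Dimensions take values in $\{0,1,\dots,\infty\}$. Let $\mu$ be the Plancherel measure of $G$.

### 1.2 Results

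In §2 we give a canonical meaning to the possibly divergent integral
$$B_\pi(v,w)=\int_N(\pi(n)v,w)\,\chi(n)^{-1}dn\qquad(v,w\in V_\pi).$$

**Theorem A (Plancherel theorem).**

1. For every irreducible unitary $\pi$, the form $B_\pi$ is positive semidefinite. It is the reproducing kernel of a Hilbert space $M_\pi\subset\mathrm{Wh}(\pi)$, and $M_\pi$ is weak-$*$ dense in $\mathrm{Wh}(\pi)$. In particular $\dim M_\pi=\dim\mathrm{Wh}(\pi)$.

2. For $W\in C_c^\infty(N\backslash G,\chi)$ and $\ell\in M_\pi$, define $\widehat W(\pi,\ell)\in H_\pi$ by
$$(v,\widehat W(\pi,\ell))=\int_{N\backslash G}\ell(\pi(g)v)\,\overline{W(g)}\,dg\qquad(v\in V_\pi).$$
Let $(\ell_k)$ be an orthonormal basis of $M_\pi$. Then $W\mapsto\sum_k\widehat W(\pi,\ell_k)\otimes\ell_k$ extends to a unitary equivalence
$$L^2(N\backslash G,\chi)\;\cong\;\int^\oplus H_\pi\otimes M_\pi\,d\mu(\pi).$$

3. For every smooth vector $W$ of $L^2(N\backslash G,\chi)$ and every $g\in G$,
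$$W(g)=\int\sum_k\ell_k\big(\pi(g)\widehat W(\pi,\ell_k)\big)\,d\mu(\pi),$$
with absolute convergence.

In the next two theorems, $G$ is the group of real points of a connected reductive algebraic group. This restriction comes only from the character formulas quoted in §1.4. Those formulas define the Rossmann orbit $\Omega_\pi$, the wave front set $\mathrm{WF}(\pi)$, and the coefficients $c_{\mathcal O}(\pi)$ of the wave front cycle.

The Liouville measure of a symplectic manifold $(X,\varpi)$ of dimension $2k$ is $|\varpi^k|/(k!(2\pi)^k)$. For $k=0$ it is counting measure. We write $\operatorname{vol}$ for its total mass.

**Theorem B (multiplicities).** For every irreducible tempered $\pi$, the intersection of $S$ with each orbit in $\Omega_\pi$ is a symplectic submanifold of that orbit, and
$$\dim M_\pi=\dim\mathrm{Wh}(\pi)=\operatorname{vol}(\Omega_\pi\cap S).$$
This number is $0$ if $\mathcal O\not\subset\mathrm{WF}(\pi)$. It is the positive integer $c_{\mathcal O}(\pi)$ if $\mathcal O$ is a maximal orbit in $\mathrm{WF}(\pi)$. It is $\infty$ in all other cases.

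Thus
$$L^2(N\backslash G,\chi)\cong\int^\oplus\operatorname{vol}(\Omega_\pi\cap S)\cdot\pi\;d\mu(\pi).$$
In particular, the irreducible subrepresentations are exactly the discrete series $\pi$ with $\mathcal O\subset\mathrm{WF}(\pi)$.

**Theorem C.** Let $\pi$ be any irreducible unitary representation. If $\mathcal O\not\subset\mathrm{WF}(\pi)$, then $\mathrm{Wh}(\pi)=0$. If $\mathcal O$ is maximal in $\mathrm{WF}(\pi)$, then $\dim\mathrm{Wh}(\pi)=c_{\mathcal O}(\pi)$.

### 1.3 Previous work and what is new

*Maximal unipotent subgroups.* In this case the Plancherel theorem goes back to Harish-Chandra and Wallach. Wallach [W1] proves inversion for $K$-finite Schwartz functions when $G$ has compact center, using a convergence theorem of Beuzart-Plessis. He gives bundle and direct integral versions in [W2]. Beuzart-Plessis [BP] treats quasi-split groups without $K$-finiteness. Van den Ban [vdB] proves the uniform estimates and Maass–Selberg relations of Harish-Chandra's approach.

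*Other orbits.* Gomez [Go] and Gan–Gomez [GGo] prove Plancherel theorems for unipotent radicals of Siegel parabolic subgroups. Their multiplicity spaces are subspaces of $\mathrm{Wh}(\pi)$, which they identify when the character has compact stabilizer in the Levi factor.

*Whittaker functionals.* Over $p$-adic fields, the analogue of Theorem C is due to Mœglin and Waldspurger [MW]. Deng [De] recently proved nonvanishing there at the nonmaximal orbits. Over $\mathbb R$, the Mœglin–Waldspurger statement is a conjecture [GS, §1], described as a long-standing open problem in [JLLMZ]. Partial results include Matumoto's for principal orbits and for complex groups [Ma], and the existence criterion for $GL_n$ [GGS]. Existence at maximal orbits for classical groups and generic $L$-parameters is proved in [JLLMZ]. Harris [Ha] expressed $c_{\mathcal O}(\pi)$, for tempered $\pi$, as a volume of $\Omega_\pi\cap S$.

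*What is new.* We obtain the Plancherel theorem for all nilpotent orbits, its exact spectrum and multiplicities, and the conjecture for all irreducible unitary representations. We do not treat nonunitary representations.

*Sources of ideas.* Regularized integrals of matrix coefficients are used in [SV, §6.3], [LM] and [BP]. Our regularization is an integration by parts that needs no temperedness. It is an analytic counterpart of the isomorphism $N\times S\cong f+\mathfrak n^\perp$ of Kostant and Gan–Ginzburg [GGi]. The operators of §3 imitate the compact open subgroups used by Rodier and in [MW], in the spirit of Nelson–Venkatesh [NV]. The slice coordinates of §6 come from Rao and Barbasch–Vogan; see [Ha, §2].

### 1.4 Results quoted

**(F1)** The group $G$ is of type I, and $\pi(\alpha)$ is of trace class for irreducible unitary $\pi$ and $\alpha\in C_c^\infty(G)$. We have $\|\alpha\|_2^2=\int\|\pi(\alpha)\|_{HS}^2\,d\mu(\pi)$, and $\mu$ is carried by the tempered dual. The closed invariant subspaces of $\int^\oplus H_\pi\otimes M_\pi\,d\mu$ are the spaces $\int^\oplus H_\pi\otimes M'_\pi\,d\mu$, for measurable fields of closed subspaces $M'_\pi\subset M_\pi$. See [Di] and [W3, Chapter 14]. Every smooth vector of a unitary representation $R$ is a finite sum of vectors $R(\alpha)x$ with $\alpha\in C_c^\infty(G)$ [DM].

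Write $\beta_\Omega$ for the Liouville measure of a coadjoint orbit $\Omega$. It is a tempered measure on $\mathfrak g$. Let $\Theta_\pi$ be the character of $\pi$. Near $0$ put
$$\theta_\pi(X)=j(X)\Theta_\pi(\exp X),\qquad j(X)=\det\Big(\frac{\sinh(\operatorname{ad}X/2)}{\operatorname{ad}X/2}\Big)^{1/2}.$$

**(F2)** (Rossmann [R1]; see [Ha, Theorem 3.1].) For irreducible tempered $\pi$ there is a finite union $\Omega_\pi$ of coadjoint orbits such that $\theta_\pi(X)=\int e^{i\langle\xi,X\rangle}d\beta_{\Omega_\pi}(\xi)$ as generalized functions near $0$.

**(F3)** (Harish-Chandra [HC], Barbasch–Vogan [BV], Rossmann [R2]; see also [ScV].) Let $\pi$ be irreducible. Then $\theta_\pi$ is a locally integrable function. On each component of the regular set of a Cartan subalgebra, it is an exponential polynomial divided by the product of the positive roots. Taylor expansion of the numerators gives an expansion $\theta_\pi\sim\sum_{k\ge0}\theta_k$. For every $A$, a sufficiently long truncation has remainder $O(|X|^A|\operatorname{disc}X|^{-1/2})$, and $|\operatorname{disc}|^{-1/2}$ is locally integrable.

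There is an integer $d_\pi$ such that $\theta_k$ is homogeneous of degree $k-d_\pi$. Each $\theta_k$ is the Fourier transform, with kernel $e^{i\langle\xi,X\rangle}$, of an invariant tempered distribution $\beta_k$. The leading term is
$$\beta_0=\sum c_{\mathcal O'}(\pi)\,\beta_{\mathcal O'},$$
a sum over nilpotent orbits of dimension $2d_\pi$. Every $\beta_k$ is supported in $\mathrm{WF}(\pi):=\operatorname{supp}\beta_0$.

For tempered $\pi$, the measures $r^{-d_\pi}\beta_{\Omega_\pi}(r\,\cdot)$ converge to $\beta_0$ as $r\to\infty$ [Ha, Corollary 2.3 and §3].

## 2. The regularized integral

For $t\ge1$ put $a_t=\exp((\log t)h)$ and $\chi_t(n)=\chi(a_tna_t^{-1})$. Thus $\operatorname{Ad}(a_t)=t^j$ on $\mathfrak g_j$, and $\chi_t(\exp Z)=e^{it^2\langle f,Z\rangle}$. For $\Phi\in C_c^\infty(G)$ put
$$I_t(\Phi)=\int_N\Phi(n)\chi_t(n)^{-1}dn,\qquad I=I_1 .$$
Let $dZ$ be the Lebesgue measure on $\mathfrak n$ corresponding to $dn$.

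Write $L_X\Phi(g)=\frac{d}{ds}\Phi(e^{sX}g)|_{s=0}$ and $R_X\Phi(g)=\frac{d}{ds}\Phi(ge^{sX})|_{s=0}$. Let $\mathcal D$ be the algebra of families $D=(D_t)$ of operators that are noncommutative polynomials, with constant coefficients, in
$$t^{-1},\qquad t^{-1}L_X,\qquad t^{-1}R_X\qquad(X\in\mathfrak g_{\le1}).$$

**Lemma 1.** Let $p$ be a polynomial function on $N$ with $p(1)=0$. There is $D\in\mathcal D$ such that $t\,I_t(p\Phi)=I_t(D_t\Phi)$ for all $t\ge1$ and all $\Phi\in C_c^\infty(G)$.

*Proof.* Say that $p$ has weight $w$ if $p(a_tna_t^{-1})=t^wp(n)$. Weights are nonnegative integers, and only constants have weight $0$.

For $X\in\mathfrak g_{2-k}$ with $k\ge1$, the polynomial $p_X(n)=\langle f,\operatorname{Ad}(n)X\rangle$ has weight $k$. Its differential at $1$ is $Z\mapsto\langle[f,Z],X\rangle$. Since $\operatorname{ad}f$ embeds $\mathfrak n$ in $\mathfrak g_{\ge-1}$, these differentials span $\mathfrak n^*$. By the graded Nakayama lemma, the $p_X$ generate the ideal of polynomials vanishing at $1$.

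We use induction on the weight $w\ge1$ of $p$. We may assume $p=qp_X$, where $X\in\mathfrak g_{2-k}$ and $q$ has weight $w-k$. Extend a homogeneous basis of $\mathfrak n$ to a homogeneous basis $Y_a\in\mathfrak g_{j_a}$ of $\mathfrak g$. Write $\operatorname{Ad}(n)X=\sum c_a(n)Y_a$. Then $R_X\Phi=\sum c_aL_{Y_a}\Phi$ on $N$, and $qc_a$ has weight $w+j_a-2$.

Multiply this identity by $q$, apply $I_t$, and integrate by parts in the terms with $Y_a\in\mathfrak n$. If $Y_a\notin\mathfrak n$, then $j_a\le1$ and $\langle f,Y_a\rangle=0$. We therefore obtain
$$it\,I_t(qp_X\Phi)=I_t(q\,t^{-1}R_X\Phi)-\sum_{Y_a\notin\mathfrak n}I_t(qc_a\,t^{-1}L_{Y_a}\Phi)+t^{-1}\sum_{Y_a\in\mathfrak n}I_t\big(L_{Y_a}(qc_a)\,\Phi\big).$$
The polynomials on the right have weights $w-k$, at most $w-1$, and $w-2$ respectively. Each is constant or is covered by the induction hypothesis. ∎

Fix a Euclidean space $E$ and a homomorphism $G\to SL(E)$ with finite kernel and closed image. We use it to regard $g$ as a matrix, with Hilbert–Schmidt norm $\|g\|$. Fix $\eta\in C_c^\infty(\operatorname{End}E)$ equal to $1$ on the unit ball. For $R\ge1$ put
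$$y=t(g-1),\qquad\sigma_t(g)=(1+\|y\|^2)^{1/2},\qquad\eta_{t,R}(g)=\eta(y/R).$$
The exponential and logarithm series terminate on $\mathfrak n$ and $N$. Hence:

> $(*)$ For $Z\in\mathfrak n$, each of $\sigma_t(\exp(Z/t))$ and $1+|Z|$ is bounded by a constant times a fixed power of the other, uniformly in $t\ge1$.

**Lemma 2.** For each $r\ge0$ there are a finite set $\mathcal D_r\subset\mathcal D$ and a constant $C$ with the following property. Let $t\ge1$, and let $F\in C^\infty(G)$ satisfy
$$\|F\|_{t,r}:=\max_{D\in\mathcal D_r}\,\sup_N\,\sigma_t^{-r}|D_tF|<\infty .$$
Then $I_t(F):=\lim_{R\to\infty}I_t(\eta_{t,R}F)$ exists, and for all $R\ge1$,
$$t^d|I_t(\eta_{t,R}F)|\le C\|F\|_{t,r},\qquad t^d|I_t(F)-I_t(\eta_{t,R}F)|\le CR^{-1}\|F\|_{t,r}.$$

*Proof.* Write $\Phi=\sigma_t^{-2}\Phi+\sum_{a,b}y_{ab}\cdot\sigma_t^{-2}y_{ab}\Phi$. Apply Lemma 1 to the matrix entries of $n-1$. This gives $D^{ab}\in\mathcal D$ such that $I_t(\Phi)=I_t(T\Phi)$ for $\Phi\in C_c^\infty(G)$, where
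$$T\Phi=\sigma_t^{-2}\Phi+\sum_{a,b}D_t^{ab}(\sigma_t^{-2}y_{ab}\Phi).$$

We have $t^{-1}L_Xy=X+Xy/t$ and $t^{-1}R_Xy=X+yX/t$. So these operators act on functions of $y$ as affine vector fields whose coefficients are bounded uniformly in $t$. Consequently, any fixed element of $\mathcal D$ applied to $\sigma_t^{-2}$ or $\sigma_t^{-2}y_{ab}$ gives $O(\sigma_t^{-1})$. Applied to $\eta_{t,R}$, it gives $O(1)$. Both bounds are uniform in $t$ and $R$.

Fix $k$. By Leibniz's rule, for a suitable finite set $\mathcal D_r$,
$$|T^k(\eta_{t,R}F)|\le C\sigma_t^{r-k}\|F\|_{t,r}\quad\text{on }N.$$
By $(*)$, we can choose $k$ so that $t^d\int_N\sigma_t^{r+1-k}dn$ is bounded in $t$. This proves the first inequality. For $R'\ge R$, the function $T^k((\eta_{t,R'}-\eta_{t,R})F)$ is supported where $\sigma_t\ge R$. This proves convergence and the second inequality. ∎

Let $\mathcal A_r$ be the Fréchet space of smooth functions on $G$ all of whose iterated left and right derivatives are $O(\|g\|^r)$. Put $\mathcal A=\bigcup_r\mathcal A_r$. By Lemma 2, $I_t$ extends to a functional on $\mathcal A$ that is continuous on each $\mathcal A_r$. Such an extension is unique, because $\eta_{1,R}F\to F$ in $\mathcal A_{r+1}$ for $F\in\mathcal A_r$.

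By uniqueness, the usual changes of variable remain valid. With $\varrho=\operatorname{tr}(\operatorname{ad}h|_{\mathfrak n})$, $F^*(g)=\overline{F(g^{-1})}$ and $n\in N$,
$$I(F(\cdot\,n))=\chi(n)I(F),\qquad I(F^*)=\overline{I(F)},\qquad I(F)=t^{\varrho}I_t\big(F(a_t\cdot a_t^{-1})\big).\tag{1}$$

Matrix coefficients of smooth vectors of a unitary representation lie in $\mathcal A_0$. We define
$$B_\pi(v,w)=I\big(g\mapsto(\pi(g)v,w)\big).$$
This is a continuous Hermitian form on $V_\pi$, and $B_\pi(\cdot,w)\in\mathrm{Wh}(\pi)$.

Let $\alpha\in C_c^\infty(G)$, and let $(e_i)$ be an orthonormal basis of $H_\pi$. Then
$$I\big(g\mapsto\operatorname{tr}(\pi(\alpha)^*\pi(g)\pi(\alpha))\big)=\sum_iB_\pi(\pi(\alpha)e_i,\pi(\alpha)e_i).\tag{2}$$
Indeed, differentiation in $g$ replaces the two copies of $\alpha$ by derivatives $\alpha'$ and $\alpha''$. The series for the trace therefore converges in $\mathcal A_0$, and each derivative is bounded by a product $\|\pi(\alpha')\|_{HS}\|\pi(\alpha'')\|_{HS}$.

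**Lemma 3.** Let $F_t\in\mathcal A$, where $t\to\infty$ along a sequence. Assume:

- There is $r$ such that, for every $D\in\mathcal D$, we have $|D_tF_t(\exp(Z/t))|\le C_D(1+|Z|)^r$ for all $Z\in\mathfrak n$ and all large $t$.
- The functions $u_t(Z)=e^{-it\langle f,Z\rangle}F_t(\exp(Z/t))$ converge pointwise to some $u\in L^1(\mathfrak n)$.

Then $t^dI_t(F_t)\to\int_{\mathfrak n}u(Z)\,dZ$.

*Proof.* By $(*)$ and Lemma 2, uniformly in large $t$,
$$t^dI_t(F_t)=\int_{\mathfrak n}\eta_{t,R}(\exp(Z/t))\,u_t(Z)\,dZ+O(R^{-1}).$$
For fixed $R$, the integrands are uniformly bounded and supported in a fixed compact set. So the integral tends to $\int\eta(Z/R)u(Z)\,dZ$. Now let $R\to\infty$. ∎

## 3. Rescaled operators

Put $\mathfrak m=[e,\mathfrak g]=(\mathfrak g^e)^\perp$. By $\mathfrak{sl}_2$-theory, $\mathfrak g=\mathfrak m\oplus\mathfrak g^f$, the radical of $\omega$ is $\mathfrak g^f\subset\mathfrak g_{\le0}$, and $\mathfrak n$ is Lagrangian in $(\mathfrak m,\omega)$. Choose a complementary Lagrangian $\mathfrak n'\subset\mathfrak m$.

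Give $\mathfrak m$ its Liouville measure, written $dZ\,dP$ on $\mathfrak n\oplus\mathfrak n'$. Fix a Lebesgue measure $dY$ on $\mathfrak g^f$, and give $\mathfrak g$ the product measure. With these choices, Fourier inversion for the kernel $e^{i\omega}$ has no constants, both on $\mathfrak m\times\mathfrak m$ and on $\mathfrak n\times\mathfrak n'$.

Let $\pi$ be irreducible and unitary. For $X\in\mathfrak g$ and $\phi\in C_c^\infty(\mathfrak g)$ put
$$\pi_t(X)=e^{-it\langle f,X\rangle}\pi(\exp(X/t)),\qquad\mathrm{Op}_t(\phi)=\int_{\mathfrak g}\phi(X)\pi_t(X)\,dX .$$
For large $t$, the operator $\mathrm{Op}_t(\phi)$ lies in $\pi(C_c^\infty(G))$.

For bounded $X,Y$ and large $t$, put $X*_tY=t\log(e^{X/t}e^{Y/t})$. Then
$$\pi_t(X)\pi_t(Y)=e^{i\lambda_t(X,Y)}\pi_t(X*_tY),\qquad\lambda_t(X,Y)=t\langle f,X*_tY-X-Y\rangle.\tag{3}$$
By the Baker–Campbell–Hausdorff formula, $X*_tY\to X+Y$ and $\lambda_t\to\omega/2$, locally uniformly with all derivatives.

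A *convergent family* is a family $\phi_t\in C_c^\infty(\mathfrak g)$, defined for large $t$, that has supports in a fixed compact set and converges with all derivatives to a limit $\phi$. Changing variables by (3) gives
$$\pi_t(Z)\mathrm{Op}_t(\phi_t)=\mathrm{Op}_t(\phi_t^Z),\qquad\phi_t^Z(X)\to e^{i\omega(Z,X)/2}\phi(X-Z).\tag{4}$$
The convergence holds with all derivatives in $(Z,X)$, for bounded $Z\in\mathfrak g$. Also $\mathrm{Op}_t(\phi)^*=\mathrm{Op}_t(\overline{\phi(-\,\cdot)})$. Differentiating or integrating (4) in $Z$, and taking adjoints, gives:

> $(**)$ The families $\mathrm{Op}_t(\phi_t)$, with $\phi_t$ convergent, are closed under adjoints and products. They are also closed under left and right multiplication by $t^{-1}\pi(X)$ for $X\in\mathfrak g_{\le1}$.

Fix a Euclidean norm on $\mathfrak g$ for which the $\mathfrak g_j$ are orthogonal. Let $Q$ be the closed unit ball of $\mathfrak g^e$. Choose $\psi\in C_c^\infty(\mathfrak g)$ with $\psi\ge0$ and $\psi(0)>0$, and put $A_t=\mathrm{Op}_t(\psi)$. Then $A_tA_t^*=\mathrm{Op}_t(\varphi_t)$ for a convergent family $\varphi_t$ with limit
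$$\varphi(X)=\int_{\mathfrak g}\psi(X+X')\,\psi(X')\,e^{-i\omega(X,X')/2}dX'.$$

For $y\in\mathfrak g^e$ define
$$\kappa(y)=\int_{\mathfrak n}\int_{\mathfrak g^f}\varphi(Z+Y)e^{i\langle y,Y\rangle}dY\,dZ .$$
Decomposing $X'$ along $\mathfrak n\oplus\mathfrak n'\oplus\mathfrak g^f$ gives
$$\kappa(y)=\int_{\mathfrak n'}\Big|\int_{\mathfrak n}\int_{\mathfrak g^f}\psi(Z+P+Y)\,e^{i\langle y,Y\rangle-i\omega(Z,P)/2}dY\,dZ\Big|^2dP .$$
If $\psi$ has small support and $y\in Q$, the inner integral at $P=0$ has positive real part. We may therefore fix $\psi$ so that
$$\kappa\ge0,\qquad\kappa>0\text{ on }Q,\qquad\kappa(0)=1.\tag{5}$$

## 4. Recovering all Whittaker functionals

Put
$$C_t=t^{(d-\varrho)/2}\,\pi(a_t)A_t\pi(a_t)^{-1}\in\pi(C_c^\infty(G)).$$
For $\ell\in\mathrm{Wh}(\pi)$, the functional $\ell\circ C_t$ is bounded on $H_\pi$. Write it as $(\cdot,z)$, and put $x_t(\ell)=C_tz\in V_\pi$. Then
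$$\ell\circ C_tC_t^*=(\cdot,x_t(\ell)),\qquad\ell(x_t(\ell))=\|\ell\circ C_t\|^2.\tag{6}$$

**Proposition 4.** For all $\ell\in\mathrm{Wh}(\pi)$ and $v\in V_\pi$, we have $B_\pi(v,x_t(\ell))\to\ell(v)$ as $t\to\infty$.

*Proof.* Put $W_v(g)=\ell(\pi(g)v)$. Since $\ell$ is bounded by a Sobolev norm, $|W_v(g)|\le C_v\|g\|^{r_0}$ with $r_0$ independent of $v$. By (1) and (6), $B_\pi(v,x_t(\ell))=t^dI_t(F_t)$, where
$$F_t(g)=\ell\big(\pi(a_t)\mathrm{Op}_t(\varphi_t)\pi(g)\pi(a_t)^{-1}v\big).$$
We check the hypotheses of Lemma 3.

*Bounds.* Let $X\in\mathfrak g_j$ with $j\le1$. Applying $t^{-1}R_X$ to $F_t$ replaces $v$ by $t^{j-1}\pi(X)v$, and $t^{j-1}\le1$. Applying $t^{-1}L_X$ replaces $\varphi_t$ by another convergent family, by $(**)$. So it suffices to prove
$$|W_v(a_te^{X/t}e^{Z/t}a_t^{-1})|\le C_v'(1+|Z|)^r\qquad(Z\in\mathfrak n)\tag{7}$$
for $X$ in a fixed compact subset of $\mathfrak g$ and large $t$, with $r$ independent of $v$.

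Choose a complement $\mathfrak l'$ to $\mathfrak l$ in $\mathfrak g_1$, so that $\mathfrak g=\mathfrak n\oplus\mathfrak l'\oplus\mathfrak g_{\le0}$. Fix a small $\varepsilon>0$. If $|Z|\le\varepsilon t$, the inverse function theorem gives
$$e^{X/t}e^{Z/t}=e^{Z'/t}e^{Y_1/t}e^{Y_0/t},$$
where $Z'\in\mathfrak n$, $Y_1\in\mathfrak l'$ and $Y_0\in\mathfrak g_{\le0}$ all have size $O(1+|Z|)$. By $N$-equivariance, the left side of (7) equals
$$\big|W_v\big(e^{Y_1}\exp(t^{-1}\operatorname{Ad}(a_t)Y_0)\big)\big|.$$
The second factor stays in a compact set. The first grows polynomially, because $Y_1$ is nilpotent. This proves (7) when $|Z|\le\varepsilon t$.

If $|Z|\ge\varepsilon t$, then $\|a_t^{\pm1}\|$ is polynomially bounded in $|Z|$. In that case (7) follows directly from the growth bound for $W_v$.

*The limit.* Write $X=Z'+Y_1+Y_0$ along the same direct sum. For bounded $X$ we have $X=Z'_t*_tY_{1,t}*_tY_{0,t}$, with factors in the three summands that converge to $Z'$, $Y_1$ and $Y_0$. Note the following:

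- $\ell\circ\pi(a_t)\pi_t(Z'_t)=\ell\circ\pi(a_t)$;
- $t^{-1}\operatorname{Ad}(a_t)Y_{0,t}\to0$;
- $\langle f,\mathfrak g_{\le1}\rangle=0$ and $\omega(Y_1,Y_0)=0$.

Hence (3) gives, locally uniformly in $X$,
$$\ell\big(\pi(a_t)\pi_t(X)\pi(a_t)^{-1}v\big)\longrightarrow W_\infty(X):=e^{-i\omega(Z',X)/2}\,W_v(e^{Y_1}).$$
For $Z\in\mathfrak n$ we have $W_\infty(X+Z)=e^{-i\omega(Z,X)/2}W_\infty(X)$. Also $W_\infty$ is the constant $\ell(v)$ on $\mathfrak n\oplus\mathfrak g^f$.

By (3) again, the functions $u_t$ of Lemma 3 converge to
$$u(Z)=\int_{\mathfrak g}\varphi(X)e^{i\omega(X,Z)/2}W_\infty(X+Z)\,dX=\int_{\mathfrak g}\varphi(X)W_\infty(X)e^{-i\omega(Z,X)}dX .$$
This is a Schwartz function on $\mathfrak n$. By Fourier inversion and (5),
$$\int_{\mathfrak n}u=\int_{\mathfrak n\oplus\mathfrak g^f}\varphi\,W_\infty=\kappa(0)\,\ell(v)=\ell(v).$$
Lemma 3 completes the proof. ∎

**Proof of Theorem A(1).** Take $\ell=B_\pi(\cdot,v)$. By (6), $B_\pi(v,x_t(\ell))=\overline{\ell(x_t(\ell))}=\|\ell\circ C_t\|^2$. Proposition 4 then gives
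$$B_\pi(v,v)=\lim_{t\to\infty}\|\ell\circ C_t\|^2\ge0.\tag{8}$$

Let $M_\pi$ be the completion of $\{B_\pi(\cdot,w):w\in V_\pi\}$ for the inner product $(B_\pi(\cdot,w),B_\pi(\cdot,w'))=B_\pi(w',w)$. The formula $\ell(v)=(\ell,B_\pi(\cdot,v))$ embeds $M_\pi$ in $\mathrm{Wh}(\pi)$. For any orthonormal basis $(\ell_k)$,
$$B_\pi(v,w)=\sum_k\ell_k(v)\overline{\ell_k(w)}.\tag{9}$$
Proposition 4 shows that $M_\pi$ is weak-$*$ dense. Finite-dimensional subspaces are weak-$*$ closed, so the dimensions agree. ∎

**Proposition 5.** Put $\Lambda_t=t^dI_t\big(g\mapsto\operatorname{tr}(A_t^*\pi(g)A_t)\big)$. Then $\Lambda_t\to\dim\mathrm{Wh}(\pi)$ in $[0,\infty]$.

*Proof.* The space $V_\pi$ is separable. By Gram–Schmidt, $M_\pi$ has an orthonormal basis of the form $\ell_k=B_\pi(\cdot,v_k)$. By (1), (2) and (9),
$$\Lambda_t=I\big(g\mapsto\operatorname{tr}(C_t^*\pi(g)C_t)\big)=\sum_k\|\ell_k\circ C_t\|^2 .$$
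Every term is nonnegative and tends to $1$, by (8). This proves the claim whether the basis is finite or infinite. ∎

## 5. The Plancherel and inversion formulas

**Proof of Theorem A(2).** Choose measurable orthonormal bases $e_i(\pi)$ of the $H_\pi$, and a dense sequence $\alpha_j$ in $C_c^\infty(G)$. The sections $B_\pi(\cdot,\pi(\alpha_j)e_i(\pi))$ span a dense subspace of each $M_\pi$. Their inner products are measurable in $\pi$, since they are limits of cut-off integrals. They make $(M_\pi)$ a measurable field.

Every element of $C_c^\infty(N\backslash G,\chi)$ has the form $\alpha_\chi(g)=\int_N\alpha(ng)\chi(n)^{-1}dn$ with $\alpha\in C_c^\infty(G)$. Unfolding gives
$$(v,\widehat{\alpha_\chi}(\pi,\ell))=\ell(\pi(\bar\alpha)v).\tag{10}$$
In particular, $\widehat{\alpha_\chi}(\pi,\ell)$ is a well-defined vector of $H_\pi$, and (10) holds for all $v\in H_\pi$.

Unfolding also gives $\|\alpha_\chi\|^2=I(F)$, where, by (F1),
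$$F(x)=\int_G\alpha(xg)\overline{\alpha(g)}\,dg=\int\operatorname{tr}\big(\pi(\bar\alpha)^*\pi(x)\pi(\bar\alpha)\big)\,d\mu(\pi).$$
The $\mathcal A_0$-seminorms of the last integrand are $\mu$-integrable, by (F1) and the bound following (2). Lemma 2 and dominated convergence therefore allow us to apply $I$ under the integral sign. By (2), (9) and (10),
$$\|\alpha_\chi\|^2=\int\sum_k\|\widehat{\alpha_\chi}(\pi,\ell_k)\|^2d\mu(\pi).$$
So the transform extends to an isometry. It is $G$-equivariant by its definition.

By (F1), the image is $\int^\oplus H_\pi\otimes M'_\pi\,d\mu$ for closed subspaces $M'_\pi\subset M_\pi$. For almost every $\pi$, the transforms of all the $(\alpha_j)_\chi$ lie in $H_\pi\otimes M'_\pi$. For such $\pi$, let $\ell\in M_\pi$ be orthogonal to $M'_\pi$. Then (10) gives $\ell\circ\pi(\bar\alpha_j)=0$ for all $j$, so $\ell=0$. Hence the isometry is onto. ∎

**Proof of Theorem A(3).** Let $R$ denote right translation. By (F1), we may assume $W=R(\alpha)W_1$ with $\alpha\in C_c^\infty(G)$ and $W_1\in L^2(N\backslash G,\chi)$. Then
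$$\widehat W(\pi,\ell_k)=\pi(\alpha)\widehat{W_1}(\pi,\ell_k)\in V_\pi$$
for almost every $\pi$.

Put $\alpha^g(x)=\overline{\alpha(g^{-1}x)}$. Then $W(g)=(W_1,(\alpha^g)_\chi)$ and $\pi(\overline{\alpha^g})=\pi(g)\pi(\alpha)$. By part (2) and (10),
$$W(g)=\int\sum_k\ell_k\big(\pi(g)\pi(\alpha)\widehat{W_1}(\pi,\ell_k)\big)\,d\mu(\pi).$$
The convergence is absolute by Cauchy–Schwarz. ∎

*Remark.* Suppose $N$ is maximal unipotent. Every element of Wallach's Whittaker Schwartz space, $K$-finite or not, is a smooth vector of $L^2(N\backslash G,\chi)$. Since $I$ commutes with integration of wave packets, the wave packet formula of [W1, §10] identifies $B_\pi$, almost everywhere and up to normalization, with his sum of products of Jacquet integrals. So Theorem A(3) specializes to his inversion formula. This identification is not used below.

## 6. The multiplicity formula

For a positive measure $\nu$ of polynomial growth on $\mathfrak g^e$, and $\phi\in C_c^\infty(\mathfrak g)$, put
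$$\tau_\nu(\phi)=\int_{\mathfrak g^e}\int_{\mathfrak g^f}\phi(Y)e^{i\langle y,Y\rangle}dY\,d\nu(y).$$
Write $\hat\phi(\xi)=\int_{\mathfrak g}\phi(X)e^{i\langle\xi,X\rangle}dX$. Fourier inversion on $\mathfrak m$ gives
$$\tau_\nu(\phi)=\int_{\mathfrak g^e}\int_{\mathfrak m}\hat\phi([X,f]+y)\,dX\,d\nu(y).\tag{11}$$

**Lemma 6.** Suppose there are a sequence $t\to\infty$, numbers $m(t)>0$ and a measure $\nu_\infty$ as above such that
$$m(t)^{-1}\operatorname{tr}\mathrm{Op}_t(\phi_t)\to\tau_{\nu_\infty}(\phi)\tag{12}$$
for every convergent family $\phi_t\to\phi$. Then $\Lambda_t/m(t)\to\int\kappa\,d\nu_\infty$ along this sequence.

*Proof.* Apply Lemma 3 to $F_t(g)=m(t)^{-1}\operatorname{tr}(A_t^*\pi(g)A_t)$.

By $(**)$, each $D_tF_t$ is a finite sum of functions
$$m(t)^{-1}\operatorname{tr}\big(\mathrm{Op}_t(\phi'_t)^*\pi(g)\mathrm{Op}_t(\phi''_t)\big)$$
with convergent families $\phi'_t$ and $\phi''_t$. By $(**)$ and (12), $\|\mathrm{Op}_t(\phi_t)\|_{HS}^2=O(m(t))$ for every convergent family. So $D_tF_t$ is bounded on $G$, uniformly in $t$.

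By (4) and (12), for $Z\in\mathfrak n$,
$$u_t(Z)=m(t)^{-1}\operatorname{tr}\big(\pi_t(Z)\mathrm{Op}_t(\varphi_t)\big)\to\int_{\mathfrak g^e}\int_{\mathfrak g^f}\varphi(Y-Z)e^{i\langle y,Y\rangle}dY\,d\nu_\infty(y).$$
The limit is bounded and compactly supported in $Z$. Its integral over $\mathfrak n$ is $\int\kappa\,d\nu_\infty$. ∎

### 6.1 Slice coordinates

Put $\Psi(X,s)=\operatorname{Ad}(e^X)(f+s)$ for $X\in\mathfrak m$ and $s\in\mathfrak g^e$. Its differential at the origin is the isomorphism $(X,s)\mapsto[X,f]+s$. Fix a small product neighborhood $U$ of the origin on which $\Psi$ is a bi-Lipschitz diffeomorphism. Let $J(X,s)$ be its Jacobian, normalized by $J(0,0)=1$.

**Lemma 7.** Every coadjoint orbit $\Omega$ meets $S$ transversally, in a possibly empty symplectic submanifold. Let $\nu_\Omega$ be the Liouville measure of $\Omega\cap S$, regarded as a measure on $\mathfrak g^e$. Then $\Psi^*\beta_\Omega=J(X,s)\,dX\,d\nu_\Omega(s)$ on $U$.

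*Proof.* For $\xi=f+s\in S$, let $\omega_\xi(X,Y)=\langle\xi,[X,Y]\rangle$ on $\mathfrak m$. Put $\mathfrak m_j=\mathfrak m\cap\mathfrak g_j$. The form $\omega$ pairs $\mathfrak m_j$ with $\mathfrak m_{2-j}$. Since $s\in\mathfrak g_{\ge0}$, we have $\langle s,[\mathfrak m_i,\mathfrak m_j]\rangle=0$ for $i+j>0$. So $\omega^{-1}\omega_\xi$ is unipotent. Hence $\omega_\xi$ is nondegenerate on $\mathfrak m$ and has the same Liouville measure as $\omega$.

Since $\mathfrak m=(\mathfrak g^e)^\perp$, it follows that $\mathfrak g=[\mathfrak m,\xi]\oplus\mathfrak g^e$. For $\xi\in\Omega\cap S$, it also follows that
$$T_\xi\Omega=[\mathfrak m,\xi]\oplus T_\xi(\Omega\cap S)$$
is a symplectically orthogonal decomposition. This proves the first assertion, and the formula for the Liouville density at $X=0$.

In general, $\operatorname{Ad}(e^{-X})\circ d\Psi$ is the map $(X',s')\mapsto[E_XX',\xi]+s'$, where $E_X=(1-e^{-\operatorname{ad}X})/\operatorname{ad}X$. It is the identity on the second factor. So, relative to their values at $X=0$, the Liouville density and the Lebesgue Jacobian are both given by the determinant of the induced map $\mathfrak m\to\mathfrak g/\mathfrak g^e=\mathfrak m^*$. At $X=0$ this map is $\pm\omega_\xi$, whose determinant is independent of $s$. This proves the formula. ∎

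Put $\delta_t=t\operatorname{Ad}(a_t)$ on $\mathfrak g^e$. It acts on $\mathfrak g^e\cap\mathfrak g_j$ by $t^{j+1}$, where $j\ge0$. Let $\beta$ be a finite sum of measures $\beta_\Omega$, and let $\nu$ be the corresponding sum of the $\nu_\Omega$. Let $\nu_t$ be the image of $\nu$ under $\delta_t^{-1}$.

Dilation by $t^{-2}$ sends $\beta_\Omega$ to $t^{\dim\Omega}\beta_{t^{-2}\Omega}$. The map $t^{-2}\operatorname{Ad}(a_t)^{-1}$ fixes $f$, preserves $S$, and sends $\nu_\Omega$ to $t^{\dim\Omega-2d}\nu_{t^{-2}\Omega}$. Apply Lemma 7 to $t^{-2}\Omega$, and rescale $X$ by $t$. For $b$ nonnegative or Schwartz, we get
$$\int_{t^2\Psi(U)}b\Big(\frac{\xi-t^2f}{t}\Big)d\beta(\xi)=\iint_{tU}b\Big(t\big(\Psi(\tfrac Xt,\tfrac yt)-f\big)\Big)\,J(\tfrac Xt,\tfrac yt)\,dX\,d\nu_t(y).\tag{13}$$

**Lemma 8.** Let $\mathsf v=\nu(\mathfrak g^e)$. There are a sequence $t\to\infty$, numbers $m(t)\ge1$ and a measure $\nu_\infty$ of polynomial growth such that, for every convergent family $\phi_t\to\phi$,
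$$m(t)^{-1}\int\hat\phi_t\Big(\frac{\xi-t^2f}{t}\Big)d\beta(\xi)\to\tau_{\nu_\infty}(\phi).$$
They can be chosen as follows.

- If $\mathsf v<\infty$, then $m(t)=1$ and $\nu_\infty$ is $\mathsf v$ times the Dirac mass at $0$.
- If $\mathsf v=\infty$, then $m(t)\to\infty$ and $\nu_\infty(Q)\ge1$.

*Proof.* If $\mathsf v<\infty$, then $\nu_t$ converges to the stated Dirac mass, because $\delta_t^{-1}$ contracts $\mathfrak g^e$ to $0$.

Suppose $\mathsf v=\infty$, and put $m(t)=\nu_t(Q)=\nu(\delta_tQ)$. This increases to $\infty$. Take $b$ in (13) to be the indicator function of a large ball. Since $\beta$ is tempered, we see that $m(t)$ is finite and that $t^{-A}m(t)\to0$ for some $A$.

For each integer $k\ge1$, choose $t\ge k$ at which $t^{-A}m(t)$ is at least half its supremum on $[k,\infty)$. Along this sequence, for all $R\ge1$,
$$\nu_t(RQ)\le\nu_t(\delta_RQ)=m(Rt)\le2R^Am(t).$$
A subsequence of $\nu_t/m(t)$ therefore converges vaguely to a measure $\nu_\infty$ of polynomial growth. Since $Q$ is compact, $\nu_\infty(Q)\ge1$.

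In both cases, the measures $\nu_t/m(t)$ converge vaguely and have uniformly polynomial growth. Take $b=\hat\phi_t$ in (13). The integrand on the right converges locally uniformly to $\hat\phi([X,f]+y)$. It is uniformly rapidly decreasing, because $\Psi$ is bi-Lipschitz on $U$. After division by $m(t)$, the integral therefore converges to $\tau_{\nu_\infty}(\phi)$, by (11).

It remains to treat $\xi\notin t^2\Psi(U)$. There $\zeta=(\xi-t^2f)/t$ satisfies $|\zeta|\ge ct$ for some $c>0$, and hence $|\xi|=O(|\zeta|^2)$. Since $\beta$ is tempered and the $\hat\phi_t$ are bounded in Schwartz space, this region contributes $O(t^{-A'})$ for every $A'$. ∎

### 6.2 Proof of the volume formula in Theorem B

Let $\pi$ be tempered and let $\phi_t\to\phi$ be a convergent family. Then $\phi_t^\sharp=\phi_t/j(\cdot/t)$ is also a convergent family with limit $\phi$. By (F2),
$$\operatorname{tr}\mathrm{Op}_t(\phi_t)=\int\widehat{\phi_t^\sharp}\Big(\frac{\xi-t^2f}{t}\Big)d\beta_{\Omega_\pi}(\xi).$$
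So Lemma 8 gives (12), with $\mathsf v=\operatorname{vol}(\Omega_\pi\cap S)$. Now apply Lemma 6 and (5) along the sequence.

If $\mathsf v<\infty$, then $\Lambda_t\to\mathsf v\,\kappa(0)=\mathsf v$. If $\mathsf v=\infty$, then $\int\kappa\,d\nu_\infty>0$ and $m(t)\to\infty$, so $\Lambda_t\to\infty$. In both cases, Proposition 5 gives
$$\dim\mathrm{Wh}(\pi)=\operatorname{vol}(\Omega_\pi\cap S).\qquad∎$$

## 7. Wave front sets

**Proof of Theorem C.** Let $\phi_t\to\phi$ be a convergent family, and put $b_t=\widehat{\phi_t^\sharp}$. We have
$$\operatorname{tr}\mathrm{Op}_t(\phi_t)=\int\phi_t^\sharp(X)\,e^{-it\langle f,X\rangle}\,\theta_\pi(X/t)\,dX .$$
Use the remainder estimate and the homogeneity in (F3). For a sufficiently large fixed $K$, they give
$$\operatorname{tr}\mathrm{Op}_t(\phi_t)=\sum_{k=0}^Kt^{2(d_\pi-k)}\,\beta_k\big(\xi\mapsto b_t(t(\xi-f))\big)+o(1).\tag{14}$$
Outside any fixed neighborhood of $f$, the test functions in (14) decrease faster than every power of $t$ in all Schwartz seminorms. So only the germs of the $\beta_k$ at $f$ matter.

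If $f\notin\mathrm{WF}(\pi)$, these germs vanish. Then (12) holds with $m(t)=1$ and $\nu_\infty=0$. Lemma 6 and Proposition 5 give $\mathrm{Wh}(\pi)=0$.

Now suppose $\mathcal O$ is maximal in $\mathrm{WF}(\pi)$. Then $d=d_\pi$. Near $f$ we have $\mathrm{WF}(\pi)=\mathcal O$ and $\beta_0=c_{\mathcal O}(\pi)\beta_{\mathcal O}$. Also $\mathcal O\cap S=\{f\}$, because this intersection is discrete by Lemma 7 and is stable under the contractions $t^{-2}\operatorname{Ad}(a_t)^{-1}$. By homogeneity and Lemma 8 for $\beta_{\mathcal O}$, the term $k=0$ in (14) tends to $c_{\mathcal O}(\pi)\int_{\mathfrak g^f}\phi$.

We show that the terms with $k\ge1$ tend to $0$. Regard $\beta_k$ as an invariant generalized function, homogeneous of degree $d-k-\dim\mathfrak g$. Its pullback under the submersion $G\times S\to\mathfrak g$ is independent of the first variable. In the chart $\Psi$, it is therefore a generalized function of $s$ alone. It is supported at $s=0$, so it is a finite combination of derivatives $\partial^\gamma\delta(s)$ of the Dirac function.

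The maps $r^2\operatorname{Ad}(a_r)$ fix $f$ and act on $\mathfrak g^e\cap\mathfrak g_j$ with weight $j+2\ge2$. Under them, our generalized function has degree $2(d-k-\dim\mathfrak g)$. By $\mathfrak{sl}_2$-theory, $\delta(s)$ has degree
$$-\sum_j(j+2)\dim(\mathfrak g^e\cap\mathfrak g_j)=-\dim\mathfrak g-\dim\mathfrak g^e=2(d-\dim\mathfrak g).$$
Every $\partial^\gamma$ that occurs thus has weight $2k$, and so has order at most $k$.

Each derivative of the test function in (14) costs at most a factor $O(t)$. Hence, up to a negligible error, the $k$-th term is bounded by a constant times
$$t^{2(d-k)}\,t^k\int_{\mathfrak m}(1+t|X|)^{-2d-1}dX=O(t^{-k}).$$

So (12) holds with $m(t)=1$ and with $\nu_\infty$ equal to $c_{\mathcal O}(\pi)$ times the Dirac mass at $0$. Lemma 6 and Proposition 5 give $\dim\mathrm{Wh}(\pi)=c_{\mathcal O}(\pi)$. ∎

**End of the proof of Theorem B.** Theorem C gives the first two cases in the last assertion. For the third, suppose that $\mathcal O\subset\mathrm{WF}(\pi)$ and that $\operatorname{vol}(\Omega_\pi\cap S)$ is finite. We must show that $\mathcal O$ is maximal.

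Formula (13) with $b=1$ gives $\beta_{\Omega_\pi}(t^2\Psi(U))=O(t^{2d})$. On the other hand, $f\in\operatorname{supp}\beta_0$, so (F3) gives
$$\liminf_{t\to\infty}t^{-2d_\pi}\beta_{\Omega_\pi}(t^2\Psi(U))\ge\beta_0(\Psi(U))>0 .$$
Hence $d\ge d_\pi$, and $\mathcal O$ is maximal in $\mathrm{WF}(\pi)$. ∎
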